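\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\poly}{poly}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\algbox}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\linewidth}#1\end{minipage}}\par\medskip}

\title{Massively Parallel Directed Reachability and Exact Shortest Paths\\ in Polylogarithmic Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the MPC model, an input of size $N$ is spread over machines with $N^\delta$ memory each and $N^{1+\gamma}$ memory in total. For every constant $\gamma>0$, connectivity of an undirected graph of diameter $D$ takes $O(\log D)$ rounds. Directed reachability and exact shortest paths have instead been subject to the transitive closure bottleneck. Even on sparse graphs, known algorithms use either polynomially many rounds or at least quadratic total memory.

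We show that {\bf for every $\gamma>0$ there is a $\delta<1$ for which both problems take polylogarithmically many rounds}, on all directed graphs. More precisely, if $\gamma>1-\delta$, then exact single-source shortest paths with polynomially bounded nonnegative integer lengths take $\log^{O(1)}N$ rounds. If also $\delta>2/3$, then single-source reachability takes $O(\log^2D)$ rounds. The algorithms are randomized. Their total memory is below Hesse's lower bound on the size of shortcut sets.

The main idea is {\em two-sided pruning}. For each vertex of a small random sample, we delete either its descendants, which are already reached, or its ancestors, which cannot be reached yet. The remaining graph has few edges between any two vertices. We show how to cover the paths of such a graph by subgraphs that each fit on one machine.
\end{abstract}

\section{Introduction}

The Massively Parallel Computation (MPC) model \cite{ksv10,gsz11,bks13} describes systems such as MapReduce and Spark. It can simulate a PRAM, and it can also solve a polynomially large subproblem on one machine in a single round. A central goal of the area is to identify the problems on which this extra power gives a real speedup.

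Undirected connectivity is one such problem. Andoni, Song, Stein, Wang and Zhong \cite{asswz18} solved it in $O(\log D)$ rounds with total memory $N^{1+\gamma}$, for any constant $\gamma>0$. With linear memory, $O(\log D+\log\log n)$ rounds suffice \cite{bdelm19,cc22}. Approximate distances in undirected graphs can also be found in polylogarithmic time with near-linear resources \cite{asz20,li20}.

Much less is known once edges have directions or distances must be exact. Repeated squaring of the adjacency matrix takes $O(\log D)$ rounds, but it stores $n^2$ entries even when the graph is sparse. With near-linear work, a line of PRAM algorithms reaches depth $n^{1/2+o(1)}$ \cite{fin18,jls19,cfr20,cf23,rhmgz23}. The recent improvements in \cite{abps26,hlmt26} apply to graphs that are not sparse. For polylogarithmic depth, Kogan and Parter \cite{kp26} solve reachability with work $\wt O(T^{\omega/2})$, where $\omega$ is the matrix multiplication exponent and $T$ is the size of the transitive closure. A sparse graph can have $T=\Theta(n^2)$.

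These algorithms add {\em shortcut edges} to the graph, and that method has a known limit. Hesse \cite{hes03} constructed graphs with $n^{1+\eps}$ edges that need $n^{2-\eps}$ shortcuts to reach polylogarithmic diameter. To our knowledge, no MPC algorithm for these problems on sparse graphs has combined polylogarithmically many rounds, local memory $n^{1-\Omega(1)}$ and total memory $n^{2-\Omega(1)}$.

We give {\bf polylogarithmic-round algorithms for directed reachability and exact shortest paths, with strongly sublinear local memory and total memory arbitrarily close to linear in the exponent}. For example, on sparse graphs, local memory $n^{0.91}$ and total memory $n^{1.1}$ suffice.

\subsection{The MPC model}

We use the parameters of \cite{asswz18}.

\begin{definition}[$(\gamma,\delta)$-MPC model]
An input of $N$ words is distributed over machines with $\Theta(N^\delta)$ words each and $O(N^{1+\gamma})$ words in total. A word has $\Theta(\log N)$ bits. In one round, every machine computes locally and then sends and receives at most as many words as it can store. The parallel time is the number of rounds.
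\end{definition}

\subsection{Our Results}

The input is a directed graph $G=(V,E)$ and a source $\sigma\in V$. Let $n=|V|$ and $N=|V|+|E|$. Let $D\ge2$ bound the number of edges needed to get from $\sigma$ to any vertex that it can reach. The algorithms do not need to know $D$, and their local computations take polynomial time.

\medskip\noindent{\bf Directed reachability:} The goal is to list the vertices reachable from $\sigma$.

\begin{theorem}[Reachability, restatement of Theorem~\ref{thm:reach}]\label{thm:introreach}
For all constants $\delta\in(2/3,1)$ and $\gamma>1-\delta$, a randomized $(\gamma,\delta)$-MPC algorithm solves single-source reachability in $O(\log^2D)$ rounds with high probability. It may return {\rm FAIL}, but it never returns a wrong set.
\end{theorem}

\noindent{\bf Exact shortest paths:} In the SSSP problem, edges have nonnegative integer lengths bounded by $\poly(N)$. The goal is to output all distances from $\sigma$ and a shortest path tree.

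\begin{theorem}[Exact SSSP, restatement of Theorem~\ref{thm:sssp}]\label{thm:introsssp}
For all constants $\delta\in(0,1)$ and $\gamma>1-\delta$, a randomized $(\gamma,\delta)$-MPC algorithm solves SSSP in $\log^{O(1)}N$ rounds with high probability. The exponent depends on $\gamma$ and $\delta$.
\end{theorem}

Thus subquadratic total memory suffices for every $\delta>0$. As far as we know, Theorem~\ref{thm:introsssp} is new even for breadth-first search in undirected graphs. It follows from a self-reduction (Theorem~\ref{thm:self}): an instance of size $N$ reduces to polylogarithmically many batches of instances of size $O(N/t)$, where each batch has total size $\wt O(tN)$. In particular, local memory $O(N/\log^cN)$ and total memory $\wt O(N)$ suffice for every constant $c$.

\begin{remark}
Andoni et al.\ \cite{asswz18} showed that an analogue of their theorem for directed graphs would give faster Boolean matrix multiplication. Their argument concerns algorithms that answer $N$ arbitrary reachability queries and work for every $\delta>0$ at a fixed $\gamma$. Our algorithms have one source, and $\delta$ depends on $\gamma$. We do not obtain a fully scalable algorithm with near-linear total memory.
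\end{remark}

\subsection{Our Techniques}

\paragraph{Thin graphs:} The {\em interval} between $q$ and $p$ consists of the vertices that lie a short distance after $q$ and a short distance before $p$. Call a graph {\em thin} if every interval fits on one machine. In a thin graph, let each vertex choose its nearest sampled ancestor and its nearest sampled descendant. Vertices that make the same two choices lie in one interval, so one machine can process them.

Along a path, ancestor sets grow and descendant sets shrink, provided their radii are adjusted suitably. The path therefore splits into $O(1)$ runs on which these sets change by at most a factor $N^\eps$. Each run makes a common choice with probability $N^{-O(\eps)}$. After $N^{O(\eps)}$ independent trials, the whole path can be traversed in $O(1)$ rounds. The choices at distance $h$ are computed from those at distance $h/2$.

\paragraph{Two-sided pruning:} In a general graph, about $N^{1-\delta}$ random {\em pivots} hit all large intervals. Suppose that we know the nearby ancestors and descendants of each pivot, and want to search $h$ steps from a set $X$. If $X$ is close to the ancestors of a pivot, then its descendants are reachable, so we record and delete them. Otherwise the search will not meet its ancestors, so we delete those. In both cases, every interval containing the pivot loses an endpoint. The remaining graph is thin.

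The deleted set depends on $X$. This is why lower bounds for shortcut sets, which must serve all sources at once, do not apply.

\paragraph{Doubling:} The ancestors and descendants needed at distance $h$ are found by $O(1)$ searches of distance $h/2$ from each pivot. This takes about $N^{1-\delta}$ copies of the graph, which explains the condition $\gamma>1-\delta$. There are $O(\log D)$ scales, each costing $O(\log D)$ rounds.

\paragraph{Shortest paths:} Going through a pivot creates a detour. We store approximate distances from each pivot over a range much longer than the detour. A path then needs at most two detours at each scale, and we obtain $(1+\eps)$-approximate distances. A known reduction makes them exact.

\paragraph{Ideas from earlier work:} Searching from random pivots goes back to Ullman and Yannakakis \cite{uy91}, and \cite{fin18,jls19} partition vertices by their relation to pivots. Our random centers are a variant of Cohen's sampling of reachability sets \cite{coh97}. Building each distance scale from the previous one is standard for hopsets \cite{coh00,hjs25}. The closest precedent for our covers is \cite{kp26}, which computes transitive closures of subgraphs around sampled vertices. Our sweep over distances resembles $\Delta$-stepping \cite{ms03}. The reduction from exact to approximate distances is due to Rozho\v{n} et al.\ \cite{rhmgz23}, building on \cite{ks97}; we include a proof for completeness.

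\subsection{Roadmap}

Section~\ref{sec:simple} states the reachability algorithm. Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:thin} treats thin graphs and pruning. Sections~\ref{sec:reach} and~\ref{sec:sssp} analyze reachability and shortest paths. Section~\ref{sec:mpc} gives the MPC implementations, and Section~\ref{sec:discussion} lists what remains open.

\section{A Batch Algorithm for Reachability}\label{sec:simple}

Here all edges have length one. Let $\Out(X,r)$ be the set of vertices at distance at most $r$ from $X$, and let $\In(X,r)$ be the set at distance at most $r$ to $X$. For $r=\infty$ we mean finite distance. An {\em $h$-search} from $X$ returns a set $Y$ with
\[
\Out(X,h)\subseteq Y\subseteq\Out(X,\infty).
\]
A backward $h$-search is an $h$-search in the reversed graph. Composing $a$ many $h$-searches gives an $ah$-search.

The algorithm has two parameters. The first, $s$, is the number of edges that one machine can process. The second, $\kappa$, is a large constant. A {\em table at scale $h$} stores three sets for each pivot $z$, satisfying
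\begin{equation}\label{eq:table}
\begin{gathered}
\In(z,\kappa h)\subseteq A_z,\qquad \In(A_z,h)\subseteq A'_z\subseteq\In(z,\infty),\\
\Out(z,\kappa h)\subseteq B_z\subseteq\Out(z,\infty).
\end{gathered}
\end{equation}
The subroutine \textsc{ThinRelax} of Section~\ref{sec:thin} propagates distance labels over distance $h$ in a thin graph.

\algbox{$\textsc{Search}_h(X)$, given the pivot set $Z$ and a table at scale $h$:
\begin{enumerate}
\item Let $U=\{z\in Z: A'_z\cap X\ne\emptyset\}$.
\item Let $B=\bigcup_{z\in U}B_z$, $A=\bigcup_{z\in Z\setminus U}A_z$ and $W=V\setminus(A\cup B)$.
\item Let $X'=X\cup\Out(B,1)$.
\item Run \textsc{ThinRelax} on $G[W]$ with radius $h$, starting with label $0$ on $X'\cap W$ and $\infty$ elsewhere.
\item Return $X'$ together with all vertices that have a finite label.
\end{enumerate}}

We set $\textsc{Search}_1(X)=\Out(X,1)$, which needs no table.

\algbox{$\textsc{Reachability}(G,\sigma)$:
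\begin{enumerate}
\item Sample $\Theta((N/s)\log N)$ edges independently and uniformly. Let $Z$ be the set of their tails.
\item For $h=2,4,8,\dots$:
\begin{enumerate}
\item For all $z\in Z$ in parallel, obtain $B_z$ from $\{z\}$ by applying $\textsc{Search}_{h/2}$ $2\kappa$ times. Obtain $A_z$ in the same way with backward searches. Obtain $A'_z$ from $A_z$ by two more backward searches.
\item Build the table of the reversed graph in the same way.
\item Let $Y=\textsc{Search}_h(\{\sigma\})$. If no edge leaves $Y$, return $Y$. Otherwise, if $h\ge n$, return FAIL.
\end{enumerate}
\end{enumerate}}

\appendix

\section{Notations}\label{sec:notation}

We take $V=\{0,\dots,n-1\}$. The {\em size} of a graph is its number of vertices plus its number of edges. From now on, $N$ may be any sufficiently large upper bound on the size. Logarithms have base two, $[a]=\{1,\dots,a\}$, and $\wt O$ hides factors polylogarithmic in $N$. The parameters $s$ and $\kappa$ are integers with $1\le s\le N$ and $1\le\kappa\le\lceil\log N\rceil$.

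``With high probability'' means with probability at least $1-N^{-c}$, for any prescribed constant $c$. Each subroutine call uses fresh randomness. There are $\poly(N)$ calls, so a union bound covers them all.

Until Section~\ref{sec:exact}, edge lengths are positive integers bounded by $\poly(N)$. A subscript on $\dist$, $\Out$ or $\In$ names the graph, and the default is $G$.

A {\em labeling} of a graph $H$ is a map $x:V(H)\to[0,\infty]$. Put
\[
\dist_H^x(v)=\min_u\bigl(x(u)+\dist_H(u,v)\bigr).
\]
A labeling $y$ is an {\em $r$-relaxation} of $x$ if $y\ge\dist_H^x$, and $y(v)\le x(u)+\dist_H(u,v)$ whenever $\dist_H(u,v)\le r$. To {\em relax} an edge $(u,v)$ of length $w(u,v)$ is to replace $y(v)$ by $\min(y(v),y(u)+w(u,v))$.

\section{Thin Graphs}\label{sec:thin}

\begin{definition}[Intervals and thinness]
For $q,p\in V(H)$, let $I_H(q,p,r)=\Out_H(q,r)\cap\In_H(p,r)$. The graph $H$ is {\em $(r,s)$-thin} if every set $I_H(q,p,r)$ induces at most $s$ edges.
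\end{definition}

An $(r,s)$-thin graph is also $(r',s)$-thin for every $r'\le r$.

\subsection{Covers}

A {\em piece} of $H$ is a subgraph with at most $s$ edges and no isolated vertices. Put $\beta=4\kappa^2$.

\begin{definition}[Cover]
A family $\mathcal P$ of pieces is an {\em $h$-cover} of $H$ if the following holds whenever $\dist_H(u,v)\le h$. Some shortest path from $u$ to $v$ is a concatenation of at most $\beta$ subpaths, each of which is a single edge or lies in a piece of $\mathcal P$.
\end{definition}

The empty family is a $\frac12$-cover. Reversing the pieces of a cover gives a cover of the reversed graph.

A {\em step} updates a labeling $y$ in two ways at once. It relaxes all edges of $H$. It also lowers $y(v)$ to $\dist_P^y(v)$, if that is smaller, for every $P\in\mathcal P$ containing $v$. Starting from $y=x$, steps preserve $\dist_H^x\le y\le x$ for any family of pieces.

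\begin{lemma}\label{lem:use}
Given an $h$-cover and an integer $a\ge1$, performing $a(\beta+1)$ steps turns any labeling $x$ into an $ah$-relaxation of $x$.
\end{lemma}
\begin{proof}
Take a shortest path of length at most $ah$. Repeatedly remove its longest prefix of length at most $h$, together with the next edge if there is one. Every block except possibly the last has length greater than $h$, so there are at most $a$ blocks. Each prefix is a shortest path between its endpoints. By the cover property, $\beta$ steps carry a label between those endpoints at exactly that cost. One more step handles the next edge.
\end{proof}

\subsection{Random Center Selection}

Fix an integer $h\ge1$ and put $\lambda=\lceil\log N\rceil+1$. Choose $a\in[\kappa]$ and $b\in[\lambda]$ uniformly, and sample each vertex of $H$ independently with probability $2^{-b}$. Let $c^+(v)$ be the sampled vertex of $\Out_H(v,ah)$ nearest to $v$, with ties broken by index. If there is none, let $c^+(v)=\bot$. Define $c^-(v)$ in the same way in the reversed graph, with independent random choices.

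The pair of maps $(c^-,c^+)$ is a {\em trial}. Its {\em cells} are the sets
\[
C_{q,p}=\{v:c^-(v)=q,\ c^+(v)=p\},\qquad q,p\ne\bot.
\]
The cells of a trial are disjoint, and
\begin{equation}\label{eq:cell}
C_{q,p}\subseteq I_H(q,p,\kappa h).
\end{equation}

\begin{lemma}\label{lem:runs}
The vertex sequence of any path of length at most $h$ can be partitioned into at most $2\kappa^2$ runs of consecutive vertices with the following property. Each run lies in one cell of a random trial with probability at least $\rho^2$, where $\rho=N^{-2/\kappa}/(8\kappa\lambda)$.
\end{lemma}
\begin{proof}
Let the path be $v_0,\dots,v_f$, and let $\ell_i$ be its length from $v_0$ to $v_i$. For $a\in[\kappa+1]$, define the nonempty sets
\[
O_i(a)=\Out_H(v_i,\ ah-\ell_i),\qquad J_i(a)=\In_H(v_i,\ ah-(\ell_f-\ell_i)).
\]
By the triangle inequality, $O_i(a)$ shrinks and $J_i(a)$ grows as $i$ increases. Since $\ell_f\le h$, for $a\in[\kappa]$ we also have
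\[
O_i(a)\subseteq\Out_H(v_i,ah)\subseteq O_i(a+1),\qquad
J_i(a)\subseteq\In_H(v_i,ah)\subseteq J_i(a+1).
\]

Consider
\[
\Phi(i)=\sum_{a=1}^{\kappa}\log|J_i(a)|+\sum_{a=1}^{\kappa}\bigl(-\log|O_i(a)|\bigr).
\]
Each of these $2\kappa$ terms is nondecreasing in $i$, and $\Phi(f)-\Phi(0)\le2\kappa\log N$. Cut the path greedily into maximal runs on which $\Phi$ increases by at most $(\log N)/\kappa$. Between the starts of two consecutive runs it increases by more than this amount. Hence there are at most $2\kappa^2$ runs.

Fix a run $v_i,\dots,v_j$. The $\kappa$ ratios $|O_i(a+1)|/|O_i(a)|$ have product at most $N$, so one of them is at most $N^{1/\kappa}$. Fix that $a$. The definition of a run gives $|O_i(a)|\le N^{1/\kappa}|O_j(a)|$. Writing $M=|O_i(a+1)|$, we obtain $|O_j(a)|\ge MN^{-2/\kappa}$. Moreover, every vertex $v$ of the run satisfies
\[
O_j(a)\subseteq\Out_H(v,ah)\subseteq O_i(a+1).
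\]

Choose $b\in[\lambda]$ with $2M\le2^b<4M$. The trial uses this pair $(a,b)$ for $c^+$ with probability $1/(\kappa\lambda)$. In that case, the probability that exactly one vertex of $O_i(a+1)$ is sampled, and that it lies in $O_j(a)$, is
\[
|O_j(a)|\,2^{-b}(1-2^{-b})^{M-1}\ge N^{-2/\kappa}/8.
\]
This vertex is then $c^+(v)$ for every $v$ in the run. So $c^+$ is constant and different from $\bot$ on the run with probability at least $\rho$.

The same argument applies to $c^-$, using $J_i(a)\subseteq\In_H(v,ah)\subseteq J_j(a+1)$. The two maps are independent.
\end{proof}

\subsection{Relaxation in a Thin Graph}

\begin{lemma}[\textsc{ThinRelax}]\label{lem:thin}
Let $H$ have size at most $N$, and let $h\le\poly(N)$ be a power of two with $h\ge1$. There is a procedure that, given a labeling $x$, returns a labeling $y$ with the following properties.
\begin{enumerate}
\item Always, $\dist_H^x\le y\le x$.
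\item If $H$ is $(\kappa h,s)$-thin, then $y$ is an $h$-relaxation of $x$ with high probability.
\item The procedure performs $O(\kappa^3\log(2h))$ batches of steps. The edges and pieces in one batch have total size $\wt O(N^{1+8/\kappa})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Starting from the empty family, we build $h'$-covers for $h'=1,2,4,\dots,h$. At scale $h'$, run $Q=\Theta(\rho^{-2}\log N)=\wt O(N^{4/\kappa})$ independent trials. For each cell, take the subgraph formed by its induced edges, and discard it if it has more than $s$ edges. The resulting family has total size $O(QN)$.

If $H$ is $(\kappa h,s)$-thin, then by \eqref{eq:cell} nothing is discarded. Fix one shortest path for each pair at distance at most $h'$. By Lemma~\ref{lem:runs} and a union bound, with high probability every run of every fixed path lies in a cell of some trial. The runs and the edges between them give at most $\beta$ subpaths. So the family is an $h'$-cover.

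It remains to compute the centers from the $(h'/2)$-cover. To find $c^-$, give each sampled vertex $u$ the label $x'(u)=u/n\in[0,1)$, and give all other vertices the label $\infty$. By Lemma~\ref{lem:use}, $2\kappa(\beta+1)$ steps produce a $\kappa h'$-relaxation $y'$ of $x'$. Since lengths are integers, $y'(v)<ah'+1$ exactly when some sampled vertex is at distance at most $ah'$ to $v$. In that case $y'(v)=\dist_H^{x'}(v)$, and its fractional part identifies $c^-(v)$. Reversing all edges gives $c^+$.

These $2Q$ computations run in parallel, each on its own copy of the previous cover. Their total size is $O(Q^2N)$. Finally, apply $\beta+1$ steps to $x$ with the last family. Property 1 holds because it holds for any family of pieces.
\end{proof}

\subsection{Two-Sided Pruning}

Sample $k=\Theta((N/s)\log N)$ edges of $G$ independently and uniformly, and let $Z$ be the set of their tails. Call $Z$ {\em good} if it meets every interval $I_G(q,p,r)$ that induces more than $s$ edges.

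For fixed $q,p$, the intervals are nested as $r$ varies. So there are at most $n^3$ nonempty intervals. One that induces more than $s$ edges is missed with probability at most $e^{-ks/N}$. Thus $Z$ is good with high probability. A set that is good for $G$ is also good for its reversal.

\begin{lemma}[Pruning]\label{lem:prune}
Let $Z$ be good, and suppose $A_z\supseteq\In(z,r)$ and $B_z\supseteq\Out(z,r)$ for every $z\in Z$. For any $U\subseteq Z$, put
\begin{equation}\label{eq:W}
W(U)=V\setminus\Bigl(\bigcup_{z\in U}B_z\ \cup\bigcup_{z\in Z\setminus U}A_z\Bigr).
\end{equation}
Then $G[W(U)]$ is $(r,s)$-thin.
\end{lemma}
\begin{proof}
Let $H=G[W(U)]$. Suppose that $I_H(q,p,r)$ induces more than $s$ edges for some $q,p\in W(U)$. Then so does its superset $I_G(q,p,r)$, which therefore contains a pivot $z$. Now $q\in A_z$ and $p\in B_z$. If $z\in U$ then $p$ was deleted, and otherwise $q$ was deleted. Both cases are contradictions.
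\end{proof}

The lemma holds for all $U$ at once, so $U$ may depend on $Z$ and on all earlier computations.

\section{Directed Reachability}\label{sec:reach}

In this section all edges have length one.

\begin{lemma}\label{lem:search}
If $A'_z\subseteq\In(z,\infty)$ and $B_z\subseteq\Out(z,\infty)$ for all $z$, then $\textsc{Search}_h(X)$ returns only vertices reachable from $X$. If $Z$ is good and \eqref{eq:table} holds, then it is an $h$-search with high probability.
\end{lemma}
\begin{proof}
Every $z\in U$ is reachable from $X$. Hence so are all vertices of $B$ and $X'$. Property 1 of Lemma~\ref{lem:thin} gives the first claim.

For the second, $G[W]$ is $(\kappa h,s)$-thin by Lemma~\ref{lem:prune}. So \textsc{ThinRelax} returns an $h$-relaxation with high probability. Take a path $v_0,\dots,v_f$ with $v_0\in X$ and $f\le h$. If the path meets $A_z$, then $v_0\in\In(A_z,h)\subseteq A'_z$, and so $z\in U$. Therefore the path avoids $A$.

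If $v_f\in B$, then $v_f$ is returned. Otherwise, consider the longest suffix of the path that avoids $B$. It lies in $W$, starts in $X'$ and has length at most $h$. Thus $v_f$ receives a finite label.
\end{proof}

\begin{lemma}\label{lem:reach}
\textsc{Reachability} never returns a wrong set. With high probability it returns a set at a scale $h<2D$, after $O(\kappa^4\log^2D)$ batches of steps.
\end{lemma}
\begin{proof}
By induction on $h$ and the first part of Lemma~\ref{lem:search}, all searches in both directions return only reachable vertices. Thus $Y$ contains $\sigma$ and is contained in $\Out(\sigma,\infty)$. If no edge leaves $Y$, the two sets are equal.

Suppose that $Z$ is good and that all searches at scale $h/2$ succeed. Then $2\kappa$ of them form a $\kappa h$-search, and two form an $h$-search. So both tables at scale $h$ satisfy \eqref{eq:table}. By induction and Lemma~\ref{lem:search}, all searches succeed with high probability. The algorithm then stops at or before the first scale $h\ge D$.

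Scale $h$ uses $O(\kappa)$ successive groups of searches, each taking $O(\kappa^3\log(2h))$ batches of steps. Summing over the scales gives the bound.
\end{proof}

\section{Shortest Paths}\label{sec:sssp}

In this section $\kappa=\lceil\log N\rceil$, so that $N^{8/\kappa}=O(1)$. We condition on $Z$ being good.

\subsection{Approximate Distances}

Let $\eps\in(0,1]$ with $1/\eps\le\log^{O(1)}N$. Choose a positive integer $L=O(\log N)$ such that $2^L$ bounds all finite distances. For $0\le j\le L$, put
\[
\Lambda=\lceil14\kappa L/\eps\rceil,\qquad R_j=\Lambda2^j,\qquad \alpha_j=1+14\kappa j/\Lambda\le1+\eps.
\]

\begin{definition}[Estimate]
A {\em level-$j$ estimate} from a set $X$ is a labeling $y$ such that $y(v)\ge\dist(X,v)$ for all $v$, and $y(v)\le\alpha_j\dist(X,v)$ whenever $\dist(X,v)\le R_j$.
\end{definition}

Relaxing all edges $\Lambda$ times gives a level-$0$ estimate. Suppose that we can compute level-$j$ estimates in both directions, where $j<L$. Write $h=2^j$, $R=R_j$ and $\alpha=\alpha_j$. Note that $\alpha\le2$ and $\kappa h\le R$. The {\em level-$j$ table} stores the following for each pivot $z$.
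\begin{itemize}
\item $B_z$ is the set where a forward estimate from $\{z\}$ is at most $2\kappa h$.
\item $A_z$ is the set where a backward estimate from $\{z\}$ is at most $2\kappa h$.
\item $A'_z$ is the set where a backward estimate from $A_z$ is at most $2h$.
\item $b_z$ is a forward estimate from $B_z$.
\end{itemize}
All four estimates have level $j$. It follows that
\begin{equation}\label{eq:wtable}
\begin{gathered}
\Out(z,\kappa h)\subseteq B_z\subseteq\Out(z,2\kappa h),\qquad \In(z,\kappa h)\subseteq A_z,\\
\In(A_z,h)\subseteq A'_z\subseteq\In(z,2\kappa h+2h).
\end{gathered}
\end{equation}

\algbox{$\textsc{Sweep}_j(X)$: Start with $y=0$ on $X$ and $y=\infty$ elsewhere.

For $\tau=0,h,2h,\dots,4R+7\kappa h$:
\begin{enumerate}
\item Let $U=\{z\in Z: y(v)\le\tau\text{ for some }v\in A'_z\}$.
\item For all $z\in U$ and $v\in V$, set $y(v)\leftarrow\min\bigl(y(v),\ \tau+6\kappa h+b_z(v)\bigr)$.
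\item Update $y$ on the set $W(U)$ of \eqref{eq:W} by running \textsc{ThinRelax} on $G[W(U)]$ with radius $h$.
\item Relax all edges of $G$.
\end{enumerate}
Return $y$.}

\begin{lemma}\label{lem:sweep}
Given a correct level-$j$ table, the output satisfies $y\ge\dist(X,\cdot)$. With high probability, it also satisfies $y(v)\le\alpha\dist(X,v)+14\kappa h$ for all $v$ with $\dist(X,v)\le2R$.
\end{lemma}
\begin{proof}
Lines 3 and 4 preserve $y\ge\dist(X,\cdot)$. If $z\in U$, then some vertex of $A'_z$ is within distance $\tau$ of $X$. By \eqref{eq:wtable}, every vertex of $B_z$ is then within distance $\tau+(4\kappa+2)h\le\tau+6\kappa h$ of $X$. So line 2 preserves the inequality as well.

By Lemmas~\ref{lem:prune} and~\ref{lem:thin}, with high probability every execution of line 3 gives an $h$-relaxation. Assume this. Let $v_0,\dots,v_f=v$ be a shortest path from $X$, with prefix lengths $\ell_i$ and $\ell_f\le2R$.

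Call $(i,\mu)$ a {\em checkpoint} if $y(v_i)\le\mu$ at the start of iteration $\tau=h\lceil\mu/h\rceil$. The pair $(0,0)$ is a checkpoint. Consider a checkpoint $(i,\mu)$ and its iteration, so that $\mu\le\tau<\mu+h$. Let $P$ be the longest subpath that starts at $v_i$ and has length at most $h$. If $P$ meets $A_z$, then $v_i\in A'_z$, and so $z\in U$. Hence one of the following cases applies.

{\em Walk: $P$ lies in $W(U)$.} Let $v_e$ be its last vertex. Line 3 gives $y(v_e)\le\mu+\ell_e-\ell_i$. If $e<f$, line 4 gives
\[
y(v_{e+1})\le\mu':=\mu+\ell_{e+1}-\ell_i.
\]
Here $\mu'>\mu+h>\tau$. Labels never increase, so $(e+1,\mu')$ is a checkpoint of a later iteration.

{\em Jump: $P$ contains a vertex $v_a\in B_z$ with $z\in U$.} Let $e$ be the largest index with $\ell_e-\ell_a\le R$. Then $b_z(v_e)\le\alpha(\ell_e-\ell_a)$, so line 2 gives
\[
y(v_e)\le\mu+7\kappa h+\alpha(\ell_e-\ell_i).
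\]
If $e<f$, line 4 gives
\[
y(v_{e+1})\le\mu':=\mu+7\kappa h+\alpha(\ell_{e+1}-\ell_i).
\]
Again $\mu'>\tau$, so $(e+1,\mu')$ is a checkpoint of a later iteration.

Continue until $e=f$. A jump with $e<f$ advances by more than $R$, so any later jump reaches $v_f$. Every checkpoint in this sequence therefore has $\mu\le\alpha\ell_i+7\kappa h\le4R+7\kappa h$, and its iteration is indeed executed. There are at most two jumps in total, which gives $y(v_f)\le\alpha\ell_f+14\kappa h$.
\end{proof}

\begin{lemma}\label{lem:approx}
With high probability, $(1+\eps)$-approximate distances from $\sigma$ can be computed by $\log^{O(1)}N$ successive edge relaxations and sweep iterations, with $O(k)$ of them running in parallel.
\end{lemma}
\begin{proof}
For $R<d\le2R$ we have $\alpha d+14\kappa h\le(\alpha+14\kappa/\Lambda)d=\alpha_{j+1}d$. By Lemma~\ref{lem:sweep}, the minimum of a level-$j$ estimate and $\textsc{Sweep}_j(X)$ is a level-$(j+1)$ estimate.

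Thus a level-$j$ estimate is the minimum of a level-$0$ estimate and $j$ sweeps, which use only the tables of levels below $j$. Build and store the tables in increasing order, for both $G$ and its reversal. Each level needs $O(1)$ estimates per pivot, and each sweep has $O(\Lambda)$ iterations. Finally, output a level-$L$ estimate from $\{\sigma\}$.
\end{proof}

\subsection{Exact Distances}\label{sec:exact}

We now allow edges of length zero. To approximate distances, replace each length $w$ by $Cw+1$, where $C=\lceil2n/\eps\rceil$. A distance $d$ becomes a value in $[Cd,Cd+n-1]$. Apply Lemma~\ref{lem:approx}, divide by $C$ and round down. The result is an integer in $[d,(1+2\eps)d]$, including when $d=0$.

\begin{lemma}[\cite{rhmgz23,ks97}]\label{lem:exact}
SSSP reduces to $O(\log^2N)$ successive computations of integer $(1+\eps)$-approximate distances, with $\eps=\Theta(1/\log N)$. These are on graphs of size $O(N)$ with nonnegative integer lengths bounded by $\poly(N)$.
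\end{lemma}
\begin{proof}
One approximate computation identifies the unreachable vertices, which we delete. Write $d(v)=\dist(\sigma,v)$, and let the positive integer $M=\poly(N)$ bound these distances. Choose a positive integer $K=\Theta(\log N)$ with $2^{K-1}\ge KM$.

For $i=0,\dots,K$, we compute an integer labeling $\phi$ with $\phi(\sigma)=0$, $\phi\ge Kd$ and
\begin{equation}\label{eq:smooth}
\phi(v)\le\phi(u)+(K+i)\dist(u,v)+2^{K-1-i}\qquad\text{for all }u,v.
\end{equation}
For $i=0$, take $\phi(v)=KM$ for all $v\ne\sigma$.

Given $\phi$ for some $i<K$, put $c=K+i+1$, $\Delta=2^{K-1-i}$ and
\[
g(v)=\min_u\bigl(\phi(u)+c\dist(u,v)\bigr).
\]
Then $g(\sigma)=0$, $g\ge Kd$ and $g(v)\le g(u)+c\dist(u,v)$. So any integer labeling $\phi'$ with $\phi'(\sigma)=0$ and $g\le\phi'\le g+\Delta/2$ works for $i+1$.

Let $u$ attain the minimum defining $g(v)$. From $g(v)\le\phi(v)$ and \eqref{eq:smooth}, we get $\dist(u,v)\le\Delta$ and $\phi(u)\le\phi(v)$. Put $T=2K\Delta$. By \eqref{eq:smooth}, every vertex $x$ on a shortest path from $u$ to $v$ satisfies
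\[
\phi(x)\le\phi(u)+T,\qquad \phi(u)\le\phi(v)\le\phi(x)+T.
\]
The path therefore lies in one of the sets $V_j=\{x:2jT\le\phi(x)<(2j+4)T\}$, $j\in\mathbb Z$. Each vertex belongs to two of these sets.

Take disjoint copies of the graphs $G[V_j]$ and multiply their lengths by $c$. Add a new source, with an edge of length $\phi(x)-2jT$ to the copy of $x$ in $V_j$. The distance to the copy of $v$ in $V_j$, plus $2jT$, is at least $g(v)$, with equality for some $j$. All distances in this graph are below $4T$. So an approximation with $\eps=1/(16K)$ has additive error at most $\Delta/2$. Taking the better copy of each vertex, and resetting the label of $\sigma$ to zero, gives $\phi'$.

At $i=K$, integrality and \eqref{eq:smooth} give $\phi(v)\le\phi(u)+2Kw(u,v)$ on every edge. Hence $\psi=\lceil\phi/(2K)\rceil$ satisfies $\psi(\sigma)=0$, $\psi\ge d/2$ and $\psi(v)\le\psi(u)+w(u,v)$. The new lengths $w(u,v)+\psi(u)-\psi(v)$ are nonnegative integers, and the new distances are $d-\psi\le d/2$.

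After $O(\log N)$ repetitions all distances are zero, and the sum of the labelings $\psi$ is $d$. Every partial sum lies between $0$ and $d$, so lengths stay polynomially bounded.

To obtain a tree, run this procedure with lengths $nw+1$. These are positive, and their shortest paths are also shortest for $w$. Each reachable vertex $v\ne\sigma$ chooses an incoming edge on which its distance is attained. Dividing the distances by $n$ and rounding down recovers the original distances.
\end{proof}

\section{Implementations in the MPC Model}\label{sec:mpc}

For constant $\delta>0$, sorting and prefix sums on $M\le\poly(N)$ words take $O(1)$ rounds with $O(M+N^\delta)$ total memory \cite{gsz11}. The same holds for copying records, looking up values by key, taking minima by key, and assigning machines to independent tasks, where $M$ includes the output size \cite[Appendix E]{asswz18}. We call these {\em basic operations}.

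A step consists of $O(1)$ basic operations and the computation of $\dist_P^y$ for each piece $P$. The pieces of a trial are formed by attaching the two centers to each endpoint of each edge and sorting.

\subsection{Directed Reachability}

\begin{theorem}\label{thm:reach}
For all constants $\delta\in(2/3,1)$ and $\gamma>1-\delta$, \textsc{Reachability} can be implemented in the $(\gamma,\delta)$-MPC model. It never returns a wrong set, and with high probability it returns $\Out(\sigma,\infty)$ in $O(\log^2D)$ rounds.
\end{theorem}
\begin{proof}
Choose $s=\Theta(N^\delta)$ so that a piece and its labels fit on one machine. Choose a constant integer $\kappa>8/(\gamma+\delta-1)$. There are at most $k=\wt O(N^{1-\delta})$ pivots, and $O(k)$ searches run at once. By Lemma~\ref{lem:thin}, their calls to \textsc{ThinRelax} use total memory
\[
\wt O(kN^{1+8/\kappa})=O(N^{1+\gamma}).
\]
Pieces are packed onto machines by prefix sums and processed locally. So a batch of steps takes $O(1)$ rounds.

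It remains to implement lines 1 and 2 of \textsc{Search} for all searches together. For each vertex, store one record of $O(k)$ words giving its membership in the table sets and in the start sets. These records occupy $O(kN^{1-\delta})$ machines. Since $\delta>2/3$, we have $k^2=o(N^\delta)$.

Each of these machines can therefore compute the Boolean matrix that records which start sets meet which sets $A'_z$ among its own vertices. The matrices have total size $O(kN)$. By basic operations, take their entrywise OR and copy it back to each machine. Each machine now knows $U$ for every search, and computes $A$ and $B$ on its own vertices.

The remaining lines are basic operations on $O(kN)$ words. Lemma~\ref{lem:reach} completes the proof.
\end{proof}

\subsection{Exact Shortest Paths}

\begin{theorem}[Self-reduction]\label{thm:self}
Let $1\le t\le N$. With high probability, SSSP on a graph of size at most $N$ can be solved in $\log^{O(1)}N$ stages, each of one of the following two kinds:
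\begin{enumerate}
\item a basic operation on $\wt O(t^2N)$ words, together with computation on individual records;
\item a batch of independent SSSP instances, each of size $O(N/t)$, with total size $\wt O(tN)$. Their lengths are bounded by $\poly(N)$, and their sources have no incoming edges.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $s=\lceil N/t\rceil$, so that $k=\wt O(t)$. Combine Lemmas~\ref{lem:approx} and~\ref{lem:exact}, sampling new pivots for each approximate computation. The auxiliary graphs of Lemma~\ref{lem:exact} are built by basic operations, and the tables occupy $\wt O(tN)$ words.

For $O(k)$ simultaneous sweeps, lines 1 and 2 and the sets $W(U)$ are computed by listing all triples of a sweep, a pivot and a vertex. There are $\wt O(t^2N)$ such triples.

By Lemma~\ref{lem:thin}, the pieces in one batch of steps have total size $\wt O(tN)$. To compute $\dist_P^y$, add a source to $P$ with an edge of length $y(v)$ to each vertex $v$ of finite label. All finite labels are polynomially bounded multiples of $1/n$, where $n$ is the number of vertices of the current graph. Multiplying by $n$ gives an SSSP instance of size $O(s)$.
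\end{proof}

Taking $t=\log^cN$ and solving each small instance on one machine gives the bound with total memory $\wt O(N)$ stated in the introduction.

\begin{theorem}\label{thm:sssp}
For all constants $\delta\in(0,1)$ and $\gamma>1-\delta$, SSSP can be solved with high probability in $\log^{O(1)}N$ rounds of the $(\gamma,\delta)$-MPC model.
\end{theorem}
\begin{proof}
Choose a constant integer $J\ge1$ such that $\eta=(1-\delta)/J$ is less than $\gamma+\delta-1$. Put $t=N^\eta$ and $N_i=N/t^i$. Apply Theorem~\ref{thm:self} recursively to depth $J$, so that instances at depth $i$ have size $\Theta(N_i)$.

To maintain this size, merge the small instances of each batch into groups by identifying their sources, and pad the last group with isolated vertices. The sources have no incoming edges, so merging does not change any distance. Each instance then has $\wt O(t^2)$ children at a time.

Instances at the same depth run in parallel on a common schedule. Those at depth $i$ have total size $\wt O(t^iN)$. For $i<J$, their basic operations use $\wt O(t^{i+2}N)$ words. An instance at depth $J$ has size $O(N^\delta)$ and is solved on one machine. The total memory is therefore
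\[
\wt O(t^{J+1}N)=\wt O(N^{2-\delta+\eta})=O(N^{1+\gamma}).
\]
Each of the $J$ levels multiplies the number of rounds by $\log^{O(1)}N$.

Since $J$ is constant and every instance has size $\Omega(N^\delta)$, all lengths are polynomial in the size of their instance. For the same reason, each instance can be given failure probability $N^{-c}$ for any constant $c$. A union bound over the $\poly(N)$ instances finishes the proof.
\end{proof}

\section{Discussion}\label{sec:discussion}

Single-source reachability distinguishes one cycle from two. The one-cycle versus two-cycles conjecture (see \cite{ns22}) therefore implies a lower bound of $\Omega(\log n)$ rounds when $D=\Theta(n)$. We do not know whether the $O(\log^2D)$ bound of Theorem~\ref{thm:introreach} can be reduced to $O(\log D)$.

We also do not know whether the condition $\gamma>1-\delta$ is necessary. Removing it entirely, with local running time bounded by a fixed polynomial, would give PRAM algorithms with work $N^{1+\eps}$ and depth $N^\eps$ for every $\eps>0$.

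Finally, as in \cite{asswz18}, local memory is measured against the input size $N$. It is strongly sublinear in the number of vertices when $|E|\le n^{1/\delta-\Omega(1)}$. Obtaining the same results with local memory $n^\delta$ at all densities remains open.

\begin{thebibliography}{99}
\small
\bibitem{asswz18} A. Andoni, Z. Song, C. Stein, Z. Wang, and P. Zhong. Parallel graph connectivity in log diameter rounds. FOCS 2018. arXiv:1805.03055.
\bibitem{asz20} A. Andoni, C. Stein, and P. Zhong. Parallel approximate undirected shortest paths via low hop emulators. STOC 2020.
\bibitem{abps26} V. Ashvinkumar, A. Bernstein, M. Probst Gutenberg, and T. Saranurak. Parallel reachability and shortest paths on non-sparse digraphs: Near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.
\bibitem{bks13} P. Beame, P. Koutris, and D. Suciu. Communication steps for parallel query processing. PODS 2013.
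\bibitem{bdelm19} S. Behnezhad, L. Dhulipala, H. Esfandiari, J. {\L}\k{a}cki, and V. Mirrokni. Near-optimal massively parallel graph connectivity. FOCS 2019.
\bibitem{cf23} N. Cao and J. T. Fineman. Parallel exact shortest paths in almost linear work and square root depth. SODA 2023.
\bibitem{cfr20} N. Cao, J. T. Fineman, and K. Russell. Efficient construction of directed hopsets and parallel approximate shortest paths. STOC 2020.
\bibitem{coh97} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. J. Comput. Syst. Sci., 1997.
\bibitem{coh00} E. Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. J. ACM, 2000.
\bibitem{cc22} S. Coy and A. Czumaj. Deterministic massively parallel connectivity. STOC 2022.
\bibitem{fin18} J. T. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. STOC 2018.
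\bibitem{gsz11} M. T. Goodrich, N. Sitchinava, and Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. ISAAC 2011.
\bibitem{hjs25} B. Haeupler, Y. Jiang, and T. Saranurak. Reducing shortcut and hopset constructions to shallow graphs. arXiv:2508.20302, 2025.
\bibitem{hes03} W. Hesse. Directed graphs requiring large numbers of shortcuts. SODA 2003.
\bibitem{hlmt26} G. Hoppenworth, G. Z. Li, S. Mahabadi, and J. Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.
\bibitem{jls19} A. Jambulapati, Y. P. Liu, and A. Sidford. Parallel reachability in almost linear work and square root depth. FOCS 2019.
\bibitem{ksv10} H. Karloff, S. Suri, and S. Vassilvitskii. A model of computation for MapReduce. SODA 2010.
\bibitem{ks97} P. N. Klein and S. Subramanian. A randomized parallel algorithm for single-source shortest paths. J. Algorithms, 1997.
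\bibitem{kp26} S. Kogan and M. Parter. $\wt O(1)$-depth parallel reachability faster than transitive closure. arXiv:2608.13231, 2026.
\bibitem{li20} J. Li. Faster parallel algorithm for approximate shortest path. STOC 2020.
\bibitem{ms03} U. Meyer and P. Sanders. $\Delta$-stepping: A parallelizable shortest path algorithm. J. Algorithms, 2003.
\bibitem{ns22} D. Nanongkai and M. Scquizzato. Equivalence classes and conditional hardness in massively parallel computations. Distributed Computing, 2022.
\bibitem{rhmgz23} V. Rozho\v{n}, B. Haeupler, A. Martinsson, C. Grunau, and G. Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. STOC 2023. arXiv:2210.16351.
\bibitem{uy91} J. D. Ullman and M. Yannakakis. High-probability parallel transitive-closure algorithms. SIAM J. Comput., 1991.
\end{thebibliography}

\end{document}
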